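\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\n}{\mathsf{n}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Dispersive shock waves in non-integrable equations of NLS type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the oscillations that follow wave breaking in the semiclassical defocusing nonlinear Schr\"odinger equation with a general nonlinearity. We prove that smooth, $\eps$-independent data which break generically produce the dispersive shock wave predicted by Gurevich and Pitaevskii from Whitham's modulation theory. The description is pointwise and includes the phase. It remains valid until the number of oscillations is a positive power of $1/\eps$, and the equation need not be integrable. The main step is a linear stability theorem for the Gurevich--Pitaevskii solution of the Korteweg--de Vries equation. Energy estimates allow perturbations of this solution to grow exponentially in the number of oscillations. We use the string equation to construct a positive conserved norm, and deduce that the growth is at most polynomial. A local smoothing estimate transfers this bound to the Schr\"odinger equation.
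\end{abstract}

\section{Introduction}

This paper concerns wave breaking in the equation
\begin{equation}\label{nls}
i\eps\psi_t+\tfrac{\eps^2}{2}\psi_{xx}=f(|\psi|^2)\psi,\qquad x\in\R,\quad 0<\eps\ll1,
\end{equation}
where $f$ is smooth on $(0,\infty)$ and $f'>0$. As $\eps\to0$, the density and velocity of $\psi$ follow the isentropic Euler equations for as long as the Euler solution is smooth \cite{Gerard1993,Grenier1998}. When that solution breaks, one observes an expanding train of rapid oscillations, called a dispersive shock wave. Gurevich and Pitaevskii \cite{GP1974} proposed to describe such a train by Whitham's modulation equations \cite{Whi1965}. This is now the standard approach in optics, superfluids and water waves \cite{EH2016}.

For integrable equations, inverse scattering justifies the proposal. See \cite{LL1983,DVZ1997} for the Korteweg--de Vries (KdV) equation and \cite{JLM1999} for the cubic case of \eqref{nls}. Without integrability, the main tool is El's fitting method \cite{El2005}, which is formal; its status is discussed in \cite{BMR2021}. The rigorous results on Whitham theory for general $f$ are of a different kind. Clarke and Marangell \cite{CM2020} showed that the Whitham characteristics give the linearized spectrum of a periodic wave near the origin; see also \cite{BNR2014,AR2022}. Nonlinear error estimates are known for modulations of plane waves \c{}\cite{DS2009,BKZ2021}. These results start from a given wavetrain and do not address how one is created. The behaviour of dispersive shocks for general $f$ is among the problems left open in \cite{CM2020}.

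The first instant of breaking is governed by a special solution $U(X,T)$ of KdV, which also solves the fourth order Painlev\'e equation $P_I^2$ \cite{Suleimanov1994,CV2007}. Dubrovin conjectured that this is so for general Hamiltonian equations \cite{Dubrovin2006}, and \cite{DGKM2015} formulates the conjecture for \eqref{nls}. Claeys and Grava proved it for KdV \cite{CG2009}. Viscous analogues are treated in \cite{ACG2025,WYZ2026}. The conjecture concerns bounded $T=O(\eps^{-4/7}(t-t_*))$, where $t_*$ is the breaking time, and so involves only boundedly many oscillations. The dispersive shock appears as $T\to\infty$, when $U$ has about $T^{7/4}$ oscillations and slopes of size $T^{3/4}$. Gronwall's inequality, which underlies the KdV approximation of \eqref{nls} in \cite{BGSS2009,CR2010}, then loses a factor $\exp(CT^{7/4})$. It cannot reach more than logarithmically many oscillations.

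Our main result, Theorem~\ref{th:main}, replaces this exponential by a power. There are absolute constants $N$ and $\sigma>0$ such that, with $\delta$ a multiple of $\eps^{2/7}$,
\[
|\psi|^2=\rho_*-\mathrm{const}\cdot\delta\,U(X,T)+O\big(\delta^2(1+|T|)^N(1+|X|)^{2/3}\big)\qquad\text{for } |T|\le\delta^{-\sigma}.
\]
The same holds for the velocity. It follows in Corollary~\ref{cor:whitham} that the solution is a modulated cnoidal wave with the parameters, edges and phase given by Whitham theory. At the end of the time interval it has of the order of $\eps^{-\sigma/2}$ oscillations. We know of no earlier theorem that follows a non-integrable equation this far into a dispersive shock. The exponent $\sigma$ is small, and we do not reach times $t-t_*$ of order one.

The new ingredient is Theorem~\ref{th:linear}, which bounds the KdV flow linearized about $U$ by a power of $T$. The Hessian of the action of $P_I^2$ is conserved and positive. Hessians of higher KdV integrals are a classical tool for solitons and periodic waves \cite{MS1993,ND2010}; see \cite{BdR2026} for localized perturbations. Here positivity alone is not enough, because the Hessian could degenerate rapidly as $T\to\infty$. We exclude this with a commutation relation between the Hessian and the two Poisson operators of KdV. It is a linearized form of Douglas's relation $[P,Q]=1$ \cite{Douglas1990}, and we use it as an uncertainty principle. To pass to \eqref{nls}, we use the weighted energy of \cite{BDD2007,BDS2010} and a smoothing estimate in the spirit of \cite{Kato1983}. The latter comes from a localized momentum, as in \cite{BGS2015}.

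Section~\ref{s2} contains the linear theory. Section~\ref{s3} recalls the Whitham description of $U$, and Section~\ref{s31} proves the main theorem. Section~\ref{s4} lists open problems. The longer calculations are in Appendices~\ref{appA}--\ref{appE}.

\section{Stability of the dispersive shock from the linear theory}\label{s2}

We consider common solutions of KdV and $P_I^2$:
\begin{align}
\mathcal N(U)&:=U_T+UU_X+\tfrac1{12}U_{XXX}=0,\label{kdv}\\
P(U)&:=X-TU+G(U)=0,\qquad G(U)=\tfrac16U^3+\tfrac1{24}(U_X^2+2UU_{XX})+\tfrac1{240}U_{XXXX}.\label{pi2}
\end{align}

The following notation is used both in the variables $(X,T)$ and in the variables $(x,t)$. Given a time scale $\tau>0$, put
\[
\ell=\tau^{3/2},\qquad d=(\tau^3+x^2)^{1/6},\qquad \|g\|_m=\sum_{j\le m}\ell^j\|\p_x^jg\|_{L^2},\qquad |g|_m=\sum_{j\le m}\ell^j\|\p_x^jg\|_{L^\infty}.
\]
We write $g\in S^p$ if $|\p_x^j\p_t^kg|\lesssim d^{\,p-3j-2k}$ for all $j,k$. Then
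\begin{equation}\label{basic}
|g|_m\lesssim\tau^{-3/4}\|g\|_{m+1},\qquad\text{and}\qquad \|g\|_m\lesssim\tau^{p/2+3/4}\quad\text{if } g\in S^p,\ p<-\tfrac32 .
\end{equation}
For $t<0$ we take $\tau=-t$. Let $w(x,t)$ be the real root of $x=tw-w^3/6$. Then $w_t+ww_x=0$, $0<-w_x\le1/\tau$, and $w\in S^1$ by homogeneity.

To continue past $t=0$, fix $\tau_1>0$. For $g$ defined on $t<0$, let $\tilde g=g$ for $t\le-\tau_1$. For $|t|\le\tau_1$, let $\tilde g$ be the second order Taylor polynomial of $g$ in $t$ about $-\tau_1$. With $\tau=\max(-t,\tau_1)$, this operation preserves $S^p$ on each of the two intervals. In the variables $(X,T)$ we write $T_1$ for $\tau_1$.

Implicit constants never depend on $\eps$ or $T_1$. The letter $M$ denotes a quantity $CT_1^N$, which may change from line to line. Its exponent $N$ depends at most on the number of derivatives involved. We fix a cutoff $\vartheta$ equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and set $\vartheta_R(X)=\vartheta(X/R)$.

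\begin{proposition}\label{p:U}
There are $T_0\ge1$ and a real $U\in C^\infty(\R^2)$ solving \eqref{kdv} and \eqref{pi2} such that, for all $m$ and all $T_1\ge T_0$,
\[
\|d^2(U-w)\|_m\lesssim|T|^{-5/4}\quad(T\le-T_0),\qquad \|d^2(U-\tilde w)\|_m\le M\quad(|T|\le T_1).
\]
\end{proposition}

The proof is in Appendix~\ref{appB}. From now on $U$ denotes this solution. With $\p=\p_X$, define
\begin{gather*}
\cA=\p_T+U\p+\tfrac1{12}\p^3,\qquad \cB=\p_T+\p U+\tfrac1{12}\p^3,\qquad \cK=\p^3+8U\p+4U_X,\\
\cL=\tfrac1{240}\p^4+\tfrac1{12}(\p U\p+U_{XX})+\tfrac12U^2-T .
\end{gather*}
The operators $\cB$ and $\cL$ are the linearizations of $\mathcal N$ and $P$. The operator $\cK$ is skew, $\cL$ is symmetric, and
\begin{equation}\label{dual}
\tfrac{d}{dT}\langle z,y\rangle=\langle\cB z,y\rangle+\langle z,\cA y\rangle .
\end{equation}
For any smooth function in place of $U$ we have the identities (Appendix~\ref{appA})
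\begin{align}
\cA P&=\cL\,\mathcal N,\label{I1}\\
\cB\cK-\cK\cA&=8\mathcal N\p+4\mathcal N_X,\label{I2}\\
\p\cL\cK-\cK\cL\p&=8(P_X-1)\p+4P_{XX}.\label{I3}
\end{align}
The function $U$ grows sublinearly and its $X$-derivatives are bounded, locally uniformly in $T$. So the usual energy estimates solve $\cA y=0$ and $\cB z=0$ in the Schwartz class, in both directions of time. For Schwartz functions put
\[
Q_T(z)=\langle\cL z,z\rangle,\qquad \tn{y}_T^2=Q_T(y_X)+Q_T(\cK y).
\]

\begin{theorem}\label{th:linear}
The form $Q_T$ is positive for every $T\in\R$. If $y$ is a Schwartz solution of $\cA y=0$, then $\tn{y(T)}_T$ is independent of $T$, and
\begin{equation}\label{linbound}
\|y(T)\|_{H^3}\le M\,\|\langle X\rangle^{2/3}y(T')\|_{H^5}\qquad\text{for all } T,T'\in[-T_1,T_1].
\end{equation}
\end{theorem}

\begin{proof}
\emph{Conservation.} Linearizing \eqref{I1} about $U$, where $P=\mathcal N=0$, gives $\cA\cL=\cL\cB$. By \eqref{dual}, $Q_T(z(T))$ is therefore constant when $\cB z=0$. If $\cA y=0$, then $\cB y_X=\p\cA y=0$, and $\cB\cK y=0$ by \eqref{I2}. Hence $\tn y$ is constant.

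\emph{Positivity.} Integration by parts gives
\begin{equation}\label{Q}
Q_T(z)=\int\Big(\tfrac1{240}z_{XX}^2+\tfrac1{12}Uzz_{XX}+\tfrac12U^2z^2\Big)+\int\Big(\tfrac1{24}U_{XX}-T\Big)z^2 .
\end{equation}
The first integrand is a positive definite form in $(z_{XX},Uz)$, because $\frac1{144}<\frac1{120}$. The second is positive for very negative $T$, by Proposition~\ref{p:U}. Any Schwartz function can be transported back to such a time by $\cB z=0$. So $Q_T$ is positive for all $T$.

\emph{The uncertainty principle.} Since $P=0$, identity \eqref{I3} reads $8\p=\cK\cL\p-\p\cL\cK$. For Schwartz functions $y$ and $g$ this gives
\[
8\langle y_X,g\rangle=\langle\cL\cK y,g_X\rangle-\langle\cL y_X,\cK g\rangle .
\]
The Cauchy--Schwarz inequality for the positive form $Q_T$ yields
\begin{equation}\label{heis}
8\,|\langle y_X,g\rangle|\le\tn y_T\,\tn g_T .
\end{equation}

\emph{Coercivity.} Let $|T|\le T_1$. By Proposition~\ref{p:U}, $|U|\le M\langle X\rangle^{1/3}$ and $U^2\ge c_0\langle X\rangle^{2/3}-M$ with $c_0>0$. The $X$-derivatives of $U$ are at most $M$. Therefore
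\begin{equation}\label{upper}
\tn g_T\le M\|\langle X\rangle^{2/3}g\|_{H^5}.
\end{equation}
Moreover, by \eqref{Q} there is $R\le M$ such that
\[
\|z\|_{H^2}^2+\|\langle X\rangle^{1/3}z\|_{L^2}^2\lesssim Q_T(z)+M\|\vartheta_Rz\|_{L^2}^2 .
\]
Take $z=y_X$. From \eqref{heis} and \eqref{upper} we have $\|\vartheta_Ry_X\|_{H^{-5}}\le M\tn y$. We now use
\begin{equation}\label{interp}
\|g\|_{L^2}\le\eta\|g\|_{H^1}+C\eta^{-5}\|g\|_{H^{-5}},\qquad0<\eta\le1,
\end{equation}
with $g=\vartheta_Ry_X$ and $\eta^{-1}$ a sufficiently large $M$. This gives
\[
\|y_X\|_{H^2}+\|\langle X\rangle^{1/3}y_X\|_{L^2}\le M\tn y .
\]
The equation $\cA y=0$ then gives $\|y_T\|_{L^2}\le M\tn y$. Integrate this from $T'$ to $T$, and bound the constant $\tn y$ by \eqref{upper} at time $T'$. This proves \eqref{linbound}.
\end{proof}

\begin{remark}
The proof uses no asymptotics of $U$ in the oscillatory zone, only polynomial upper bounds. In particular, the two edges of the zone need no separate treatment.
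\end{remark}

\section{Whitham modulation theory}\label{s3}

The modulation equations of \eqref{kdv} form a diagonal system for three Riemann invariants \cite{Whi1965}. The dispersive shock of \cite{GP1974} is a self-similar solution $T^{1/2}\beta_i(\xi)$, $\xi=X/T^{3/2}$, of this system. It was found explicitly by Potemin \cite{Potemin1988}, and it occupies the interval
\[
\xi_-=-2\sqrt3<\xi<\xi_+=2\sqrt{15}/27 .
\]
Put $\beta_0=-\frac12(\beta_1+\beta_2+\beta_3)$ and $\Pi(z)=|(z-\beta_1)(z-\beta_2)(z-\beta_3)|$. In the normalization of \cite{Claeys2010}, the invariants $\beta_1>\beta_2>\beta_3$ solve
\[
2\beta_0^2+\sum_{i=1}^3\beta_i^2=60,\qquad 2\beta_0^3+\sum_{i=1}^3\beta_i^3=-90\,\xi,\qquad \int_{\beta_3}^{\beta_2}(z-\beta_0)\sqrt{\Pi(z)}\,dz=0 .
\]
With $\mathsf m=(\beta_2-\beta_3)/(\beta_1-\beta_3)$, the corresponding cnoidal wave and phase are
\[
\mathcal U(\xi,\theta)=\frac{\beta_2+\beta_3-\beta_1}2+(\beta_1-\beta_3)\,\mathrm{dn}^2\big(2K(\mathsf m)\theta;\mathsf m\big),\qquad
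\Omega(\xi)=\frac1{30\pi}\int_{\beta_2}^{\beta_1}(z-\beta_0)\sqrt{\Pi(z)}\,dz .
\]
For $\xi\notin[\xi_-,\xi_+]$, let $\mathcal U_0(\xi)$ be the root of $\xi=\mathcal U_0-\mathcal U_0^3/6$ whose sign is opposite to that of $\xi$.

At $T=0$, equation \eqref{pi2} has only one real solution that is regular on $\R$ and asymptotic to $\mp|6X|^{1/3}$ as $X\to\pm\infty$ \cite{Moore1990,Kapaev1995}; see \cite[Section 1]{GKK2015}. A common solution of \eqref{kdv} and \eqref{pi2} is determined by its values at $T=0$, since $(U,U_X,U_{XX},U_{XXX})$ obeys an ordinary differential equation in $T$. So $U$ is the solution constructed in \cite{CV2007}, and the following result applies to it. We use these facts only in Corollary~\ref{cor:whitham}.

\begin{theorem}[Claeys \cite{Claeys2010}]\label{th:claeys}
Fix $\xi$ and let $T\to+\infty$. If $\xi_-<\xi<\xi_+$, then, with a constant phase shift $\theta_0$,
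\[
T^{-1/2}U(\xi T^{3/2},T)=\mathcal U\big(\xi,T^{7/4}\Omega(\xi)+\theta_0\big)+o(1).
\]
If $\xi\notin[\xi_-,\xi_+]$, then $T^{-1/2}U(\xi T^{3/2},T)\to\mathcal U_0(\xi)$.
\end{theorem}

\subsection{Dispersive shocks for NLS}\label{s31}

Write $\psi=\exp(q+iS/\eps)$, $u=S_x$, $\rho=e^{2q}$ and $c=\sqrt{\rho f'(\rho)}$. Then \eqref{nls} becomes
\begin{equation}\label{hydro}
q_t+uq_x+\tfrac12u_x=0,\qquad u_t+uu_x+2c^2q_x=\eps^2D(q),\qquad D(q)=\tfrac12(q_{xx}+q_x^2)_x .
\end{equation}
Choose $h(q)$ with $h'=2c$, and put
\[
r=u-h(q),\qquad s=u+h(q),\qquad \lambda=u-c,\qquad \mu=u+c .
\]
We regard $q,u,\lambda,\mu$ as functions of $v=(r,s)$, so that $q_s=-q_r=1/(4c)$. The system is then $\cR(v)=0$, where
\begin{equation}\label{riem}
\cR(v)=\big(r_t+\lambda r_x-\eps^2D(q),\ \ s_t+\mu s_x-\eps^2D(q)\big).
\end{equation}

Let $q_0,u_0$ be smooth, independent of $\eps$, and constant outside a bounded interval. The constants on the two sides may differ. At time $t_0$ we prescribe
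\begin{equation}\label{data}
\psi(x,t_0)=\exp\Big(q_0(x)+\frac i\eps\int_0^xu_0\Big).
\end{equation}
The function $\psi(x,t_0)\exp\big(-i(t-t_0)(\frac12u_0^2+f(e^{2q_0}))/\eps\big)$ solves \eqref{nls} outside a bounded interval. After subtracting it, the standard $H^m$ theory gives a unique solution with $(q-q_0,u-u_0)\in C_tH^\infty$. This solution continues for as long as $q$ stays bounded. Let $v^0=(r^0,s^0)$ be the solution with the same data when $\eps=0$ in \eqref{riem}.

\begin{definition}\label{def}
The solution $v^0$ \emph{breaks generically} at time $t_*$ if there are smooth functions $\chi(\alpha,t)$ and $V(\alpha,t)$ on $\R\times[t_0,t_*]$ such that:
\begin{itemize}
\item $\chi(\alpha,t_0)=\alpha$, $\chi_t=\lambda(V)$, and $v^0(\chi(\alpha,t),t)=V(\alpha,t)$ for $t<t_*$;
\item $q(V)$ is bounded, and $V$ is constant for large positive and for large negative $\alpha$;
\item $\chi_\alpha$ vanishes at exactly one point $(\alpha_*,t_*)$, and there $\chi_{\alpha t}<0$ and $\chi_{\alpha\alpha\alpha}>0$.
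\end{itemize}
\end{definition}

This is the usual cusp singularity, as in \cite{DGKM2015}. For example, it occurs if $s$ is initially constant and $\p_x\lambda$ initially has a unique, nondegenerate, negative minimum. Breaking in the other family reduces to this case under $x\mapsto-x$.

A star denotes the value at the breaking point. We set $x_*=\chi(\alpha_*,t_*)$ and
\begin{equation}\label{const}
\kappa=\lambda_r(v_*)=\frac{3f'(\rho_*)+\rho_*f''(\rho_*)}{4f'(\rho_*)},\qquad
\gamma=\frac{\chi_{\alpha\alpha\alpha}}{|\chi_{\alpha t}|^3}(\alpha_*,t_*),\qquad
\delta=\Big(\frac{3\eps^2}{2c_*\gamma^2}\Big)^{1/7}.
\end{equation}
The inner variables are
\begin{equation}\label{inner}
X=\frac{x-x_*-\lambda_*(t-t_*)}{\gamma\delta^3},\qquad T=\frac{t-t_*}{\gamma\delta^2}.
\end{equation}
By translation, Galilean invariance and the scaling $(x,t,\eps)\mapsto(x,t,\eps)/\gamma$, we assume in the proofs that $x_*=t_*=\lambda_*=0$ and $\gamma=1$. Then $\mu_*=2c_*$ and $\eps^2/(8c_*)=\delta^7/12$. Constants may now depend on $f$ and the data, but the exponents in $M$ may not.

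\begin{lemma}\label{l:cusp}
We have $\kappa\ne0$. For $t_0\le t<0$,
\[
v^0=v_*+(w/\kappa,0)+e,\qquad e\in S^2,\qquad s^0_x\in S^0,\qquad -\p_x\lambda(v^0)\le\tau^{-1}+C .
\]
\end{lemma}

The proof is in Appendix~\ref{appC}. Let $T_0\le T_1\le\delta^{-\sigma}$, where $\sigma>0$ will be small, and put $\tau_1=\delta^2T_1$. On $[t_0,\tau_1]$ we define the approximate solution
\begin{equation}\label{comp}
v^1=\tilde v^0+(Z/\kappa,Y),\qquad W=\delta U(X,T),\qquad Z=W-\tilde w,\qquad Y=-\frac{\eps^2W_{xx}}{16c_*^2\kappa}.
\end{equation}
Proposition~\ref{p:U} gives $\|d^2Z\|_m\lesssim\eps^2\tau^{-5/4}$ for $t\le-\tau_1$. The same bound holds with a factor $M$ for $|t|\le\tau_1$. For small $\sigma$ and $\eps$, the values of $v^1$ stay close to the range of $v^0$.

\begin{lemma}\label{l:res}
For every $m$ we have $\|\cR(v^1)\|_m\lesssim\eps^2\tau^{-11/4}$ on $[t_0,-\tau_1]$. On $[-\tau_1,\tau_1]$ we have $\|\cR(v^1)\|_m\le M\delta^{3/2}$.
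\end{lemma}

The proof is in Appendix~\ref{appD}. Next we compare a solution $(q,u)$ of \eqref{hydro} with a pair $(q^a,u^a)$ that solves \eqref{hydro} up to a residual $\mathsf R=(\mathsf R_1,\mathsf R_2)$. In terms of \eqref{riem}, $\mathsf R_1=(\cR_2-\cR_1)/(4c)$ and $\mathsf R_2=(\cR_1+\cR_2)/2$. Suppose that the differences
\[
p=q-q^a,\qquad \omega=u-u^a,\qquad \zeta=\omega-i\eps p_x
\]
lie in $H^\infty$. For any length $\ell\gtrsim\eps$ define the pointwise quantities
\[
\n_k=\sum_{j\le k}\ell^j\big(|\p_x^jp|+|\p_x^j\zeta|\big),\qquad
\mathsf r=\sum_{j\le3}\ell^j|\p_x^j\mathsf R|,\qquad
\Gamma=\sum_{j\le3}\ell^j|\p_x^{j+1}(q^a,u^a)|+|p_x|+|\zeta_x| .
\]

\begin{lemma}\label{l:energy}
Suppose that $q,u,q^a,u^a$ and $\ell\Gamma$ are bounded, and let $k\le2$.
\begin{enumerate}
\item[(i)] If $\ell$ is nonincreasing in time, there is an energy $E_k\asymp\int\n_k^2$ with $E_k'\lesssim\int(\Gamma\n_k^2+\mathsf r\,\n_k)$.
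\item[(ii)] If $\ell$ is constant and $\phi(x)$ satisfies $\ell^j|\p_x^j\phi|\lesssim1$ for $j\le3$, then
\begin{multline*}
\ell^{2k}\int\phi_x\Big[\tfrac14(\p_x^k\omega+2c\,\p_x^kp)^2+\tfrac34\eps^2(\p_x^{k+1}p)^2\Big]\\
=\frac d{dt}\,\ell^{2k}\!\int\phi\,\p_x^kp\,\p_x^k\omega+O\Big(\int\big(\Gamma+|\lambda\phi_x|+\eps^2\ell^{-3}\big)\n_k^2+\mathsf r\,\n_k\Big).
\end{multline*}
\end{enumerate}
Here $c$ and $\lambda$ are evaluated on the exact solution.
\end{lemma}

The proof is in Appendix~\ref{appE}. We first follow the solution up to time $-\tau_1$.

\begin{proposition}\label{p:before}
Enlarge $T_0$ if necessary, and let $\eps$ be small. Then the solution $v$ with data \eqref{data} exists on $[t_0,-\tau_1]$. Relative to $v^1$, and with $\ell=\tau^{3/2}$, it satisfies $\|\n_2\|_{L^2}\lesssim\eps^2\tau^{-7/4}$.
\end{proposition}

\begin{proof}
\emph{Step 1: the linearized Euler equations.} With all coefficients evaluated at $v^0$, define for $z=(a,b)$
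\[
\cM z=\big(a_t+(\lambda a)_x+\lambda_sr_xb-\lambda_ss_xa,\ \ b_t+\mu b_x+s_x(\mu_ra+\mu_sb)\big).
\]
This is the linearization of \eqref{riem} with $\eps=0$. By Lemma~\ref{l:cusp}, $|v^0_x|_m\lesssim1/\tau$ and $|s^0_x|_m\lesssim1$.

The function $\varphi=\frac12\log c-q$ satisfies $(\mu-\lambda)\varphi_r=\mu_r$. Hence $(\p_t+\mu\p_x)\varphi=\mu_x+O(1)$. Put
\[
A_j=\ell^j\|\p_x^ja\|_{L^2},\qquad B_j=\ell^j\|e^{(j-1/2)\varphi}\p_x^jb\|_{L^2}.
\]
In the energy identity for $\p_x^jb$, the weight cancels the term $(\frac12-j)\mu_x$. For $a$ we use the transport estimate \eqref{transport}. We obtain, for $j\le m$,
\begin{align*}
B_j'&\le\frac C\tau\sum_{i<j}B_i+C\|z\|_m+C\|\cM z\|_m,\\
A_j'&\le\frac{A_j}{2\tau}+\frac C\tau\Big(\sum_{i<j}A_i+\sum_{i\le j}B_i\Big)+C\|z\|_m+C\|\cM z\|_m .
\end{align*}
In the order $B_0,\dots,B_m,A_0,\dots,A_m$, the terms with coefficient $C/\tau$ are strictly lower triangular. A sum of these quantities with rapidly decreasing weights therefore grows at rate at most $\tau^{-1}+C$. Thus
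\begin{equation}\label{eul}
\|z(t)\|_m\lesssim\frac1\tau\Big(\|z(t_0)\|_m+\int_{t_0}^t|t'|\,\|\cM z(t')\|_m\,dt'\Big).
\end{equation}

\emph{Step 2: corrections.} Put $\varpi=\eps^2\tau^{-7/2}$, so that $\varpi\lesssim T_0^{-7/2}$. Define $v^{k+1}=v^k+z^k$ by
\[
\cM z^k=-\cR(v^k),\qquad z^k(t_0)=v^0(t_0)-v^k(t_0).
\]
The initial value is $O(\eps^2)$ in every $H^m$ for $k=1$, and zero for $k\ge2$. We claim that for all $k$ and $m$,
\begin{equation}\label{newton}
\|\cR(v^k)\|_m\lesssim\varpi^k\tau^{3/4},\qquad\|z^k\|_m\lesssim\varpi^k\tau^{7/4}.
\end{equation}
For $k=1$ the first bound is Lemma~\ref{l:res}. For each $k$, the first bound implies the second by \eqref{eul}, since $\frac72k-\frac74>1$. By \eqref{basic} we then have $|v^k-v^0|_m+|z^k|_m\lesssim\varpi\tau^{1/2}$.

Now $\cR(v^{k+1})=\cR(v^k+z^k)-\cR(v^k)-\cM z^k$. Each first order term here contains a factor $v^k-v^0$ or a second factor $z^k$. It is therefore $O(\varpi\tau^{-1}\|z^k\|_{m+1})$. The dispersive terms are $O(\eps^2\ell^{-3}\|z^k\|_{m+3})$, and $\eps^2\ell^{-3}=\varpi/\tau$. This proves \eqref{newton} by induction.

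\emph{Step 3: the exact solution.} Compare $v$ with $v^J$ for some $J\ge2$. They agree at $t_0$. Suppose that $\|\n_2\|_{L^2}\le\varpi\tau^{5/4}$ on an interval. If $T_0$ is large in terms of $J$, then $\Gamma\lesssim1/\tau$ there, with a constant independent of $J$. Lemma~\ref{l:energy}(i) gives
\[
(E_2^{1/2})'\le C_1\tau^{-1}E_2^{1/2}+C_J\varpi^J\tau^{3/4},
\]
with $C_1$ independent of $J$. Choose $J$ with $\frac72J-\frac74>C_1$. Then $E_2^{1/2}\lesssim\varpi^J\tau^{7/4}$, which improves the assumed bound for large $T_0$. So the solution and this estimate extend to $-\tau_1$. Finally, $\|v^J-v^1\|_3\lesssim\varpi\tau^{7/4}=\eps^2\tau^{-7/4}$ by \eqref{newton}.
\end{proof}

We now cross the breaking time. From here on we compare $v$ with $v^1$, take $\ell=\delta^3$ in Lemma~\ref{l:energy}, and use the inner variables. Write $\hat\n_k=\n_k/\delta$, and take spatial norms with respect to $dX$.

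\begin{proposition}\label{p:after}
There is an absolute constant $\sigma>0$ with the following property. If $\eps$ is small and $T_0\le T_1\le\delta^{-\sigma}$, then the solution exists up to $T=T_1$, and $\|\hat\n_2\|_{L^2}\le M\delta$ for $|T|\le T_1$.
\end{proposition}

\begin{proof}
We take $\sigma$ so small that $M\delta^{1/2}\to0$ for each of the finitely many $M$ below. By Proposition~\ref{p:before}, $\|\hat\n_2\|_{L^2}\lesssim\delta$ at $T=-T_1$. By continuity, it suffices to prove the estimate on any interval $I=[-T_1,T']$, $T'\le T_1$, on which $\|\hat\n_2\|_{L^2}\le\delta^{1/2}$. Define
\begin{gather*}
N_k=\sup_I\|\hat\n_k\|_{L^2},\qquad [g]_\varrho=\|g\|_{L^2(I\times[-\varrho,\varrho])},\\
a=\frac{\kappa(r-r^1)}\delta,\qquad p_k=\frac{\p_X^kp}\delta,\qquad b_k=\frac{\p_X^k\omega+2c\,\p_X^kp}\delta .
\end{gather*}
Since $\eps/\ell\asymp\delta^{1/2}$ and $h'=2c>0$, we have
\begin{equation}\label{split}
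\hat\n_k\lesssim\sum_{j\le k}\big(|p_j|+|b_j|+\delta^{1/2}|p_{j+1}|\big),\qquad |p_0|\lesssim|a|+|b_0| .
\end{equation}
By Lemma~\ref{l:res}, the residual in inner units satisfies $\|\delta\,\mathsf r\|_{L^2}\le M\delta$.

\emph{Step 1: energy and smoothing.} The growth rate in the time $T$ is $\delta^2\Gamma$. By Lemma~\ref{l:cusp}, $\tilde v^0$ contributes $O(1/T_1)$ to it. By Proposition~\ref{p:U}, $Z$ contributes at most $M\langle X\rangle^{-2/3}$ and $Y$ at most $M\delta$. The terms $p_x$ and $\zeta_x$ contribute $O(\delta^{1/2})$. So there is $R\le M$, which we now fix, such that
\[
\delta^2\Gamma\lesssim T_1^{-1}+M\mathbf 1_{|X|\le R}.
\]
The first term costs only a constant factor in Gronwall's inequality on $I$. Lemma~\ref{l:energy}(i) therefore gives
\begin{equation}\label{En}
N_k\le M\big([\hat\n_k]_R+\delta\big),\qquad k\le2 .
\end{equation}

For $\varrho\ge1$, apply Lemma~\ref{l:energy}(ii) with $\phi=\phi_0(X/\varrho)$, where $\phi_0'=\vartheta\ge0$. On the support of $\phi_X$ we have $|\lambda|\le M\delta\varrho^{1/3}$. Also $\delta^2\eps^2\ell^{-3}\asymp1$. Integration over $I$ gives
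\[
\frac1{\varrho\,\delta}\big([b_k]_\varrho^2+\delta\,[p_{k+1}]_\varrho^2\big)\le M(N_k^2+\delta N_k).
\]
Hence
\begin{equation}\label{Sm}
\delta^{-1/2}[b_k]_\varrho+[p_{k+1}]_\varrho\le M\varrho^{1/2}(N_k+\delta),\qquad k\le2 .
\end{equation}
Thus the fast family is small on bounded sets, and the slow family gains one derivative there.

\emph{Step 2: reduction to a local norm.} For $k=1,2$, combine \eqref{split} and \eqref{En} with \eqref{Sm} at levels $k-1$ and $k$. This gives
\[
N_k\le M(N_{k-1}+\delta)+M\delta^{1/2}N_k .
\]
In the same way, $N_0\le M([a]_R+\delta)+M\delta^{1/2}N_0$. Absorbing the last terms, we obtain $N_2\le M([a]_R+\delta)$. Since $\|a\|_{H^1}\lesssim N_2$, inequality \eqref{interp} with $\eta^{-1}$ a sufficiently large $M$ yields
\begin{equation}\label{red}
N_2\le M\Big(\sup_I\|\vartheta_Ra\|_{H^{-5}}+\delta\Big).
\end{equation}

\emph{Step 3: the equation for $a$.} Subtracting the equations for $r$ and $r^1$ gives
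\[
a_T+\frac{\lambda(v)}\delta a_X+\frac{\lambda(v)-\lambda(v^1)}\delta\,\frac{\kappa r^1_X}\delta=\frac{\kappa c_*}3\,\p_X\big(p_2+(q+q^1)_Xp_1\big)-\kappa\delta\,\cR_1(v^1),
\]
where $q^1=q(v^1)$. Let $\varrho\ge2R$, and restrict to $|X|\le2\varrho$. There, \eqref{comp} and Lemma~\ref{l:cusp} give
\[
\frac{\lambda(v)}\delta=U+O(M\varrho\,\delta^{1/2}),\qquad \frac{\kappa r^1_X}\delta=U_X+O(\delta),\qquad |(q+q^1)_X|\le M\delta .
\]
We also have $(s-s^1)/\delta=b_0+O(\delta p_0^2)$ and $|v-v_*|+|v^1-v_*|\le M\delta\varrho^{1/3}$. So for any smooth function $F$,
\[
\frac{F(v)-F(v^1)}\delta=\frac{F_r(v_*)}\kappa\,a+O\big(|b_0|+M\varrho\,\delta\,\hat\n_0\big).
\]
We apply this to $F=\lambda$, and to $F=q$, for which the leading term is $-a/(4c_*\kappa)$. The result is
\[
\cB a=H_0+\p_XH_1+\p_X^3H_3,\qquad |H_i|\le M\big(|b_0|+\varrho\,\delta^{1/2}\hat\n_1+\delta\,\mathsf r\big).
\]
By \eqref{Sm}, $[H_i]_{2\varrho}\le M\varrho\,(\delta^{1/2}N_2+\delta)$.

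\emph{Step 4: duality.} Let $T''\in I$, and let $g$ be smooth with $\|g\|_{H^5}\le1$. Solve $\cA y=0$ with $y(T'')=\vartheta_Rg$. By Theorem~\ref{th:linear}, $\|y\|_{H^3}\le M$ throughout $I$. Since $|U|\le M\langle X\rangle^{1/3}$,
\[
\|\cA(\vartheta_\varrho y)\|_{L^2}=\big\|U\vartheta_\varrho'y+\tfrac1{12}[\p^3,\vartheta_\varrho]y\big\|_{L^2}\le M\varrho^{-2/3}.
\]
Integrate \eqref{dual} for the pair $(a,\vartheta_\varrho y)$ from $-T_1$ to $T''$, and move the derivatives of the $H_i$ onto $\vartheta_\varrho y$. This gives
\[
|\langle\vartheta_Ra(T''),g\rangle|\le M\big(\varrho^{-2/3}+\varrho\,\delta^{1/2}\big)N_2+M\varrho\,\delta .
\]
By \eqref{red}, $N_2$ itself satisfies a bound of this form, with an $M$ that does not depend on $\varrho$. Choose $\varrho=2R+(4M)^{3/2}$. Then choose $\sigma$ so small that $M\varrho\,\delta^{1/2}\to0$. We obtain $N_2\le2M\varrho\,\delta$, which is the required estimate.
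\end{proof}

We can now state the main result in the original variables.

\begin{theorem}\label{th:main}
There are absolute constants $N$ and $\sigma>0$ with the following property. Let $f\in C^\infty(0,\infty)$ with $f'>0$. Let $q_0,u_0$ be smooth and constant outside a bounded interval, and suppose that the Euler solution with these data breaks generically. Define $\kappa,\gamma,\delta,X,T$ by \eqref{const} and \eqref{inner}.

Then for all small $\eps$, the solution of \eqref{nls}, \eqref{data} exists and has no zeros for $t_0\le t\le t_*+\gamma\delta^{2-\sigma}$. Its density $\rho=|\psi|^2$ and velocity $u=\eps\,\mathrm{Im}(\psi_x/\psi)$ satisfy
\begin{equation}\label{mainest}
\Big|\rho-\rho_*+\frac{\rho_*\delta}{2c_*\kappa}U(X,T)\Big|+\Big|u-u_*-\frac\delta{2\kappa}U(X,T)\Big|\le C\delta^2(1+|T|)^N(1+|X|)^{2/3}
\end{equation}
for all $X\in\R$ and $|T|\le\delta^{-\sigma}$. The constant $C$ depends only on $f$ and the data.
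\end{theorem}

\begin{proof}
Existence and the absence of zeros follow from Propositions~\ref{p:before} and \ref{p:after} with $T_1=\delta^{-\sigma}$.

Given $T$, apply them again with $T_1=\max(|T|,T_0)$. Sobolev's inequality gives $|v-v^1|\le M\delta^2$. By \eqref{comp},
\[
v^1=v_*+(\delta U/\kappa,0)+\tilde e+(0,Y),\qquad |\tilde e|+|Y|\le M\delta^2\langle X\rangle^{2/3}.
\]
Also $|\delta U|^2\le M\delta^2\langle X\rangle^{2/3}$, and $v$ stays in a fixed compact set. Now expand $\rho(v)$ and $u(v)$ about $v_*$, using $\rho_r=-\rho/(2c)$ and $u_r=\frac12$.
\end{proof}

We decrease $\sigma$, if necessary, so that $\sigma(N+1)<1$.

\begin{corollary}[Whitham description of the dispersive shock]\label{cor:whitham}
Assume the hypotheses of Theorem~\ref{th:main}, and fix $\xi\ne\xi_\pm$. Let $\eps\to0$ with
\[
t=t_*+\gamma\tau,\qquad x=x_*+\gamma\lambda_*\tau+\gamma\xi\tau^{3/2},\qquad \tau/\delta^2\to\infty,\qquad \tau\le\delta^{2-\sigma}.
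\]
Then
\[
\rho=\rho_*-\frac{\rho_*\tau^{1/2}}{2c_*\kappa}\big(\Lambda+o(1)\big),\qquad u=u_*+\frac{\tau^{1/2}}{2\kappa}\big(\Lambda+o(1)\big),
\]
where
\[
\Lambda=\begin{cases}\mathcal U\Big(\xi,\ \gamma\sqrt{2c_*/3}\;\dfrac{\tau^{7/4}\,\Omega(\xi)}\eps+\theta_0\Big),&\xi_-<\xi<\xi_+,\\[2ex] \mathcal U_0(\xi),&\xi\notin[\xi_-,\xi_+].\end{cases}
\]
\end{corollary}

\begin{proof}
Here $T=\tau/\delta^2\to\infty$ and $X=\xi T^{3/2}$. The right side of \eqref{mainest} is $O(\delta^2T^{N+1})$, which is $o(\delta)$ and hence $o(\tau^{1/2})$. Apply Theorem~\ref{th:claeys}, and note that $\delta^{7/2}=\eps/(\gamma\sqrt{2c_*/3})$.
\end{proof}

\begin{remark}
At $\tau=\delta^{2-\sigma}$, the phase varies across the shock by an amount of order $\eps^{-\sigma/2}$. The nonlinearity enters the formula only through constants. The soliton edge $\xi=\xi_+$ carries dips in the density if $\kappa>0$, and humps if $\kappa<0$. Since \eqref{mainest} is uniform across both edges, any asymptotic formula for $U$ near $\xi_\pm$ also transfers to \eqref{nls}.
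\end{remark}

\section{Discussion and open problems}\label{s4}

We have shown that generic wave breaking in \eqref{nls} creates the modulated wavetrain of Gurevich and Pitaevskii, whatever the defocusing nonlinearity. Integrability is used only for the limiting KdV equation, where it supplies the conserved norm of Theorem~\ref{th:linear}. About \eqref{nls} itself, the proof uses only local energy and momentum identities.

We have not tried to optimize $\sigma$. The following heuristic suggests a limit. At time $t_*+\tau$, the terms omitted from KdV should change the wavenumber by a relative amount $\tau^{1/2}$, and there are about $\tau^{7/4}/\eps$ oscillations. The phase in Corollary~\ref{cor:whitham} should therefore need correcting once $\tau$ reaches $\eps^{4/9}$. It would be interesting to prove the corollary for all $\eps^{4/7}\ll\tau\ll\eps^{4/9}$.

The main problem that remains is to reach $\tau$ of order one. The shock then has finite amplitude, and one expects it to obey the full four-component Whitham system studied in \cite{CM2020}. A proof would seem to need stability estimates for the periodic waves of \eqref{nls} itself, uniform up to the harmonic and soliton limits.

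Other natural questions concern coupled Schr\"odinger equations and breaking at a density where $\kappa=0$. For coupled equations with a simple breaking characteristic, we expect Theorem~\ref{th:linear} to apply once Lemma~\ref{l:energy} has been extended. When $\kappa=0$, a different inner equation is needed.

\appendix

\section{Identities for the KdV hierarchy}\label{appA}

Direct differentiation gives the Lenard relations
\[
\cK U=12\,\p\big(\tfrac12U^2+\tfrac1{12}U_{XX}\big),\qquad \cK\big(\tfrac12U^2+\tfrac1{12}U_{XX}\big)=20\,\p G .
\]
So $G$ is the gradient of a conserved integral of KdV \cite{Magri1978}. Equivalently,
\[
(U\p+\tfrac1{12}\p^3)G=G'(U)\big(UU_X+\tfrac1{12}U_{XXX}\big).
\]
The term $X-TU$ is checked by inspection, and \eqref{I1} follows. This is the known compatibility of \eqref{kdv} and \eqref{pi2}.

For \eqref{I2}, the operator $\p_T$ contributes $8U_T\p+4U_{XT}$. The remaining terms linear in $U$ sum to $\frac23U_{XXX}\p+\frac13U_{XXXX}$. The quadratic terms sum to $8UU_X\p+4(UU_X)_X$.

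For \eqref{I3}, the term $-T$ in $\cL$ contributes $-T(8U_X\p+4U_{XX})$. It remains to show that
\[
\p G'\cK-\cK G'\p=8G_X\p+4G_{XX}.
\]
The terms cubic in $U$ on both sides are $4U^2U_X\p+2(U^2U_X)_X$. For the other terms, take $U=e^{k_1X}+e^{k_2X}$, apply both sides to $e^{\xi X}$, and let $\eta$ be the exponent of the output. The linear terms agree because
\[
\tfrac1{60}(\xi+\eta)\big[\eta^5-\xi^5-5\eta\xi(\eta-\xi)(\eta^2-\eta\xi+\xi^2)\big]=\tfrac1{60}(\xi+\eta)(\eta-\xi)^5 .
\]
For the bilinear terms, put $m_i=\xi+k_i$ and $\eta=\xi+k_1+k_2$. They agree because
\begin{multline*}
\tfrac13\sum_{i=1}^2\big[\eta(\eta^2-\eta m_i+m_i^2)(m_i+\xi)-\xi(\eta+m_i)(m_i^2-m_i\xi+\xi^2)\big]+\eta\xi^3-\eta^3\xi\\
=\tfrac13(\eta^2-\xi^2)(k_1^2+k_1k_2+k_2^2).
\end{multline*}

\section{Proof of Proposition~\ref{p:U}}\label{appB}

We begin with a transport estimate. Let $\tau=-t$, $\Lambda_x\in S^{-2}$ and $-\Lambda_x\le\tau^{-1}+C_0$. Suppose that $a_t+(\Lambda a)_x+\beta a_{xxx}=F$ with $\beta$ constant. In the energy identity for $\p_x^ja$, the top order term is $-(j+\frac12)\int\Lambda_x(\p_x^ja)^2$. Since $\ell'=-3\ell/(2\tau)$, the quantities $A_j=\ell^j\|\p_x^ja\|_{L^2}$ satisfy
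\begin{equation}\label{transport}
A_j'\le\Big(\frac1{2\tau}+(j+\tfrac12)C_0\Big)A_j+\frac C\tau\sum_{i<j}A_i+\ell^j\|\p_x^jF\|_{L^2}.
\end{equation}

We seek $U=B+Z$ with $B=w$ or $B=\tilde w$, so that
\begin{equation}\label{Z}
Z_T+(BZ)_X+ZZ_X+\tfrac1{12}Z_{XXX}=-\mathcal N(B).
\end{equation}
The $H^m$ energy estimates for \eqref{Z} involve only derivatives of $B$. Replacing $B$ by $\vartheta_RB$ and letting $R\to\infty$ therefore gives unique local solutions in $H^\infty$, which continue while their $H^2$ norm is bounded. The property $XZ\in L^2$ persists, as one sees by truncating the weight, and
\begin{equation}\label{weight}
\tfrac12\tfrac d{dT}\|XZ\|_{L^2}^2=\int\big(XB-\tfrac12X^2B_X\big)Z^2+\int XZ\big(\tfrac23Z^2+\tfrac14Z_{XX}-X\mathcal N(B)\big).
\end{equation}
We shall also use the interpolation inequality \cite{NP2009}
\begin{equation}\label{NP}
\|\langle X\rangle^{2/3}Z\|_{H^m}\lesssim\|\langle X\rangle Z\|_{L^2}^{2/3}\|Z\|_{H^{3m}}^{1/3}.
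\end{equation}

\emph{Negative times.} Take $B=w$, so that $\mathcal N(B)=w_{XXX}/12\in S^{-8}$. Let $Z_n$ solve \eqref{Z} with $Z_n(-n)=0$. Sum \eqref{transport} with rapidly decreasing weights, and use the standard bound
\[
|\langle\p^j(ZZ_X),\p^jZ\rangle|\lesssim\|Z_X\|_{L^\infty}\|\p^jZ\|_{L^2}^2 .
\]
We obtain a quantity $\mathcal E_m\asymp\|Z_n\|_m$ with
\[
\mathcal E_m'\le\big(\tau^{-1}+C\|\p_XZ_n\|_{L^\infty}\big)\mathcal E_m+C\tau^{-13/4},\qquad \|\p_XZ_n\|_{L^\infty}\lesssim\tau^{-9/4}\mathcal E_2 .
\]
A continuity argument gives $\mathcal E_2\lesssim\tau^{-9/4}$ on $[-n,-T_0]$, for some $T_0$ independent of $n$. Then $\|\p_XZ_n\|_{L^\infty}\lesssim\tau^{-9/2}$, which is integrable. Hence $\mathcal E_m\lesssim\tau^{-9/4}$ for every $m$.

In \eqref{weight} we have $Xw\le0$, $-w_X\le1/\tau$ and $\|X\mathcal N(w)\|_{L^2}\lesssim\tau^{-7/4}$. Therefore
\[
\tfrac d{dT}\|XZ_n\|_{L^2}\le\frac1{2\tau}\|XZ_n\|_{L^2}+C\tau^{-7/4},
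\]
and so $\|XZ_n\|_{L^2}\lesssim\tau^{-3/4}$. Applying \eqref{NP} in the variable $X/\ell$ gives $\|d^2Z_n\|_m\lesssim\tau^{-5/4}$.

It follows that $P_n=P(w+Z_n)$ lies in $H^\infty$. By \eqref{I1}, $\cA P_n=0$. Since $w_X<0$,
\[
\tfrac d{dT}\|P_n\|_{L^2}^2=\int(w+Z_n)_XP_n^2\lesssim\tau^{-9/2}\|P_n\|_{L^2}^2 .
\]
At $T=-n$ we have $P_n=P(w)\in S^{-4}$, so $\|P_n\|_{L^2}\lesssim n^{-5/4}$ for all $T\in[-n,-T_0]$. A subsequence of $w+Z_n$ converges locally smoothly. Its limit $U$ solves \eqref{kdv} and \eqref{pi2} for $T\le-T_0$ and satisfies the first estimate of the proposition.

\emph{Later times.} Take $B=\tilde w$ on $[-T_1,T_1]$, and start \eqref{Z} from $(U-w)(-T_1)$. Here $|\p^jB_X|\lesssim1/T_1$ for every $j$. By Taylor's formula, $\mathcal N(B)\in T_1^2S^{-5}$, so $\|\langle X\rangle\mathcal N(B)\|_{H^m}\le M$. The $L^2$ energy estimate gives $\|Z\|_{L^2}\le M$.

For $k\ge1$, let $I_k(Z)=\|\p^kZ\|_{L^2}^2+\cdots$ be the $k$-th polynomial integral of KdV. Give $\p^jZ$ the weight $j+2$. The density of $I_k$ then has weight $2k+4$. Consider a monomial of weight at most $2k+4$ with at least three factors, each carrying at most $k$ derivatives. By the Gagliardo--Nirenberg inequality, its integral is bounded by $M(1+\|\p^kZ\|_{L^2}^\nu)$ for some $\nu<2$. Hence $I_k+M\asymp\|\p^kZ\|_{L^2}^2+M$ for a suitable $M$.

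Along \eqref{Z} we have $I_k'=-\langle\nabla I_k,(BZ)_X+\mathcal N(B)\rangle$. The product $Z_X\nabla I_k$ is the derivative of a differential polynomial of weight $2k+4$. So after integration by parts, $B$ occurs only through its derivatives, multiplied by monomials of weight at most $2k+4$. It follows that
\[
|I_k'|\lesssim T_1^{-1}\|\p^kZ\|_{L^2}^2+M .
\]
Gronwall's inequality gives $\|Z\|_{H^k}\le M$, and the solution exists up to $T_1$.

Since $|XB|\lesssim X^2/T_1+T_1^2$, identity \eqref{weight} gives $\|XZ\|_{L^2}\le M$. Then \eqref{NP} gives the second estimate of the proposition. By uniqueness, $U$ does not depend on $T_1$. Finally, Taylor's formula gives $P(\tilde w)\in T_1^3S^{-3}$, so $P(U)\in H^\infty$. This function solves $\cA P=0$ and vanishes at $-T_1$. It therefore vanishes identically. \qed

\section{Proof of Lemma~\ref{l:cusp}}\label{appC}

Write $V=(V_1,V_2)$. The equation for $s^0$ gives
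\[
s^0_x=\frac{\p_tV_2}{\lambda-\mu},\qquad \p_\alpha V_2=\chi_\alpha s^0_x .
\]
So $s^0_x$ is a smooth function of $(\alpha,t)$, and $\p_\alpha V_2=0$ at the breaking point. At that point $\chi_{\alpha t}=\kappa\,\p_\alpha V_1$, which shows that $\kappa\ne0$.

Use the label $\nu=\chi_{\alpha t}(\alpha_*,0)(\alpha-\alpha_*)$, and give $\nu$ weight $1$ and $t$ weight $2$. Since $\chi_\alpha\ge0$, we have $\chi_{\alpha\alpha}=0$ at the breaking point. Our normalization then gives
\[
\chi=t\nu-\tfrac16\nu^3+(\text{weight}\ge4),\qquad V=v_*+(\nu/\kappa,0)+(\text{weight}\ge2).
\]
Rescale $(x,t,\nu)=(L^3x',L^2t',L\nu')$ with $L$ small. The equation $x=\chi$ becomes
\[
x'=t'\nu'-\tfrac16\nu'^3+L\,\Xi(\nu',t',L),
\]
with $\Xi$ smooth. On the compact set $\{d(x',t')=1,\ t'\le0\}$, the root $w(x',t')$ is simple. The implicit function theorem gives $\nu'=w+O(L)$, together with all derivatives. Thus $\nu-w\in S^2$ near the origin, and there $e\in S^2$ and $s^0_x\in S^0$. Away from the origin, $v^0$ is smooth up to $t=0$ and constant for large $|x|$. So these bounds hold everywhere.

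Finally, $\p_x\lambda(v^0)=\chi_{\alpha t}/\chi_\alpha$ is bounded away from the breaking point. Near that point, integrate $\chi_{\alpha t}<0$ from $t$ to $0$ and use $\chi_\alpha(\alpha,0)\ge0$. This gives both $\chi_\alpha\gtrsim\tau$ and $\chi_\alpha\ge\tau|\chi_{\alpha t}|-C\tau^2$. Hence $|\chi_{\alpha t}|/\chi_\alpha\le\tau^{-1}+C$. \qed

\section{Proof of Lemma~\ref{l:res}}\label{appD}

We treat both intervals together. On $|t|\le\tau_1$, the constants in this appendix may contain a factor $M$. Both claims then read $\|\cR(v^1)\|_m\lesssim\eps^2\tau^{-11/4}$. The symbol $O(\cdot)$ refers to the norms $\|\cdot\|_m$, and we write $\tilde v^0=(\tilde r,\tilde s)$.

We have $\|d^2Z\|_m\lesssim\eps^2\tau^{-5/4}$, $d\ge\tau^{1/2}$ and $\eps^2\lesssim\tau^{7/2}$. Together with \eqref{basic}, these give
\begin{gather*}
|Z|_m\lesssim\tau^{1/2},\qquad |v^1_x|_m\lesssim\tau^{-1},\qquad \|v^1_{xx}\|_m+\|W_{xx}\|_m\lesssim\tau^{-7/4},\\
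\|dW_{xxx}\|_m\lesssim\tau^{-11/4},\qquad \|dZ\|_m+\|Y\|_m\lesssim\eps^2\tau^{-7/4}.
\end{gather*}
For a smooth function $F$, Taylor's formula and Lemma~\ref{l:cusp} therefore give
\begin{equation}\label{F}
F(\tilde v^0)-F(v_*)-F_r(v_*)\frac{\tilde w}\kappa\in S^2,\qquad F(v^1)-F(\tilde v^0)-F_r(v_*)\frac Z\kappa=O(\eps^2\tau^{-7/4}).
\end{equation}
Take $F=q$, and note that $q^1_xq^1_{xx}=O(\tau^{-11/4})$. We obtain
\begin{equation}\label{Dq}
\eps^2D(q^1)=-\frac{\eps^2W_{xxx}}{8c_*\kappa}+O(\eps^2\tau^{-11/4}).
\end{equation}
The leading term equals $(W_t+WW_x)/\kappa$, by \eqref{kdv}. It also equals $\mu_*Y_x$, by the definition of $Y$.

Next put
\[
\mathcal T_1=\tilde r_t+\lambda(\tilde v^0)\tilde r_x-\frac{\tilde w_t+\tilde w\tilde w_x}\kappa=\p_t\tilde e_1+(\lambda(\tilde v^0)-\tilde w)\tilde r_x+\tilde w\,\p_x\tilde e_1,\qquad
\mathcal T_2=\tilde s_t+\mu(\tilde v^0)\tilde s_x .
\]
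Both vanish for $t\le-\tau_1$. For $|t|\le\tau_1$ they lie in $S^0$, and they vanish at $-\tau_1$ together with their first time derivatives. So there $\mathcal T_i\in\tau^2S^{-4}$, and $\|\mathcal T_i\|_m\lesssim\tau_1^{3/4}\le M\delta^{3/2}$.

Direct substitution gives
\begin{align*}
\cR_1(v^1)={}&\mathcal T_1+\Big[\frac{W_t+WW_x}\kappa-\eps^2D(q^1)\Big]+\big(\lambda(v^1)-\lambda(\tilde v^0)-Z\big)r^1_x+\big(\lambda(\tilde v^0)-\tilde w\big)\frac{Z_x}\kappa+Z\,\p_x\tilde e_1,\\
\cR_2(v^1)={}&\mathcal T_2+\big[\mu_*Y_x-\eps^2D(q^1)\big]+\big(\mu(v^1)-\mu(\tilde v^0)\big)\tilde s_x+\big(\mu(v^1)-\mu_*\big)Y_x+Y_t .
\end{align*}
The square brackets are controlled by \eqref{Dq}. The last three terms of $\cR_1$ are bounded by
\[
\tau^{-1}\cdot\eps^2\tau^{-7/4},\qquad \|d^2Z_x\|_m,\qquad \tau^{-1/2}\|Z\|_m .
\]
The third and fourth terms of $\cR_2$ are bounded by $\|Z\|_m+\|Y\|_m$ and by $\eps^2\|dW_{xxx}\|_m$. Finally, $Y_t$ is a constant multiple of $\eps^2(WW_x+\frac1{12}\delta^7W_{xxx})_{xx}$. It is therefore bounded by
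\[
\eps^2\big(\|dW_{xxx}\|_m+\tau^{-1}\|W_{xx}\|_m+\eps^2\ell^{-3}\|W_{xx}\|_{m+3}\big).
\]
Each of these quantities is $\lesssim\eps^2\tau^{-11/4}$. \qed

\section{Proof of Lemma~\ref{l:energy}}\label{appE}

By \eqref{hydro}, the complex velocity $z=u-i\eps q_x$ satisfies
\[
z_t+zz_x+2c^2q_x-\tfrac{i\eps}2z_{xx}=0 .
\]
With $z^a=u^a-i\eps q^a_x$, the differences satisfy
\begin{align*}
p_t+up_x+\tfrac12\omega_x&=-q^a_x\omega-\mathsf R_1,\\
\zeta_t+z\zeta_x+2c^2p_x-\tfrac{i\eps}2\zeta_{xx}&=-z^a_x\zeta-2\big(c^2(q)-c^2(q^a)\big)q^a_x-\mathsf R_2+i\eps\,\p_x\mathsf R_1 .
\end{align*}
In this appendix a subscript $j$ on $p,\omega,\zeta$ denotes $\p_x^j$. Differentiating $j\le2$ times gives
\begin{equation}\label{lev}
(\p_t+u\p_x)p_j+\tfrac12\omega_{j+1}=F_j,\qquad (\p_t+z\p_x)\zeta_j+2c^2p_{j+1}-\tfrac{i\eps}2\zeta_{j+2}=G_j .
\end{equation}
By Leibniz's rule, the right sides obey the pointwise bound
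\[
\ell^j(|F_j|+|G_j|)\lesssim\Gamma\n_j+\mathsf r .
\]
Indeed, since $j\le2$, every product of two differences in the commutators contains a factor $p_x$, $\omega_x$ or $\zeta_x$. We also have $|u_x|+|q_x|+\eps|q_{xx}|\lesssim\Gamma$.

(i) We have $\rho_t+(\rho u)_x=0$ and $(\p_t+u\p_x)c^2=-\frac12(c^2)'u_x$. The operator
\[
-i\eps q_x\p_x-\tfrac{i\eps}2\p_x^2=-\tfrac{i\eps}2\rho^{-1}\p_x\rho\,\p_x
\]
is skew in $L^2(\rho\,dx)$. Therefore
\[
\frac d{dt}\int\rho\big(|\zeta_j|^2+4c^2p_j^2\big)=\int\Big(4(\rho c^2)_xp_j\omega_j-2\rho(c^2)'u_xp_j^2+2\rho\,\mathrm{Re}(\bar\zeta_jG_j)+8\rho c^2p_jF_j\Big).
\]
Let $E_k$ be the sum over $j\le k$ of the integrals on the left, multiplied by $\ell^{2j}$. The derivatives of the factors $\ell^{2j}$ are nonpositive, and (i) follows.

(ii) The real part of the second equation in \eqref{lev} is
\[
(\p_t+u\p_x)\omega_k+2c^2p_{k+1}-\tfrac{\eps^2}2p_{k+3}-\eps^2q_xp_{k+2}=\mathrm{Re}\,G_k .
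\]
Multiply this by $\phi p_k$, multiply the first equation in \eqref{lev} by $\phi\omega_k$, and integrate. This gives
\begin{align*}
\frac d{dt}\int\phi p_k\omega_k={}&\int\phi_x\Big(up_k\omega_k+\tfrac14\omega_k^2+c^2p_k^2+\tfrac34\eps^2p_{k+1}^2\Big)-\frac{\eps^2}4\int\phi_{xxx}p_k^2\\
&-\eps^2\int(\phi q_xp_k)_xp_{k+1}+\int\phi\Big(u_xp_k\omega_k+(c^2)_xp_k^2+\omega_kF_k+p_k\,\mathrm{Re}\,G_k\Big).
\end{align*}
Since $\lambda=u-c$,
\[
up_k\omega_k+\tfrac14\omega_k^2+c^2p_k^2=\tfrac14(\omega_k+2cp_k)^2+\lambda p_k\omega_k .
\]
After multiplication by $\ell^{2k}$, all the remaining terms have the size stated in the lemma, because $\eps|p_{k+1}|\le|\zeta_k|$. \qed

\end{document}
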